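# The correlation energy of a heavy atom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state energy of a neutral atom of charge $Z$ lies below its Hartree–Fock energy by $(c_*+o(1))Z\ln Z$, with the constant $c_*$ predicted from the high-density electron gas. The previous bounds on this difference were of the form $O(Z^{5/3-\delta})$.

## 1. Introduction

Consider
$$H=\sum_{i=1}^Z\Big(-\Delta_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}\qquad\text{on }\bigwedge^Z L^2(\mathbb R^3;\mathbb C^2).$$
Let $E(Z)$ be its lowest eigenvalue and $E_{\rm HF}(Z)$ its minimal expectation in Slater determinants. Their difference is the *correlation energy*.

**Theorem.** *As $Z\to\infty$,*
$$E(Z)=E_{\rm HF}(Z)-c_*\,Z\ln Z+o(Z\ln Z),\qquad c_*=\frac{1-\ln 2}{3\pi^2}.$$
*Moreover, the one-body density matrices $\gamma$ of any ground state and $P$ of any Hartree–Fock minimizer satisfy $\|\gamma-P\|_1\le CZ^{2/3}$.*

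In Hartree units the coefficient is $2c_*=0.0207\ldots$

### Previous results

The terms of order $Z^{7/3}$, $Z^2$ and $Z^{5/3}$ in $E(Z)$ were established respectively by Lieb and Simon [14], by Hughes and Siedentop–Weikard, and by Fefferman and Seco [9]. Ivrii [12] obtained the third term for molecules. Hartree–Fock theory reproduces all three terms.

The best bounds on the correlation energy known to me have the form $0\le E_{\rm HF}-E\le CZ^{5/3-\delta}$ with a small $\delta>0$. They are due to Bach [1], whose first paper gives every $\delta<2/21$, and to Graf and Solovej [10]. These bounds leave even the order of magnitude open.

The order $Z\ln Z$ was derived formally by Kunz and Rueedi [13]. The law $-0.0207\,Z\ln Z$ was tested numerically by Burke, Cancio, Gould and Pittalis [4]. Rigorous computations of high-density correlation energies have concerned translation-invariant gases in or near the mean-field scaling [11, 3, 6, 2].

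### Method

We use the key idea of Ivrii's paper [12]. One expands the energy around a mean-field operator and estimates the errors by pointwise bounds on its spectral projections at the local length scale. One keeps the positive Coulomb term, so that comparing the upper and lower bounds controls the density. Finally, the aperiodicity of the Thomas–Fermi orbits gives a gain at the critical order.

We run this scheme around the Hartree–Fock operator. That operator is nonlocal and has no usable gap, so the levels near the Fermi energy need separate treatment. The pointwise bounds come from the Morawetz multiplier (compare [15]).

We also borrow two devices from Christiansen, Hainzl and Nam [6, 5]. The first is to complete a square containing the non-bosonic terms. The second is to bound a cubic operator by its anticommutator, an idea that goes back to Bell.

### Notation and quoted results

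Put $\ell=Z^{-1/3}$ and $L=\ln Z$, with $Z$ large. Constants in $\lesssim$ and $\asymp$ are independent of $Z$.

**(F1) Hartree–Fock theory** ([14], [16, §3]). A minimizer $\Omega$ exists. Let $P$ be its projection, $Q=1-P$, and $\rho$ its density. Put
$$\varphi=Z/|x|-\rho*|x|^{-1},\qquad X(x,y)=P(x,y)/|x-y|,\qquad F=-\Delta-\varphi-X.$$
Then $F$ commutes with $P$. The top occupied eigenvalue $\mu$ is nonpositive, and $h=F-\mu$ satisfies $hP\le0\le hQ$. Also $0\le X\le\rho*|x|^{-1}\lesssim Z^{4/3}$, the last bound following from the Lieb–Thirring inequality.

**(F2) Thomas–Fermi theory** [14]. One has $\varphi^{\rm TF}(x)=Z^{4/3}\Phi(|x|/\ell)$, where $\Phi$ is smooth and $\Phi(s)\asymp\min(s^{-1},s^{-4})$. Moreover $\rho^{\rm TF}=(\varphi^{\rm TF})^{3/2}/(3\pi^2)$ and $\int\rho^{\rm TF}=Z$.

**(F3)** (Solovej [16, Theorem 1.4]). For some $\epsilon_0\in(0,1)$, $\ |\varphi-\varphi^{\rm TF}|\lesssim|x|^{-4+\epsilon_0}+1$.

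**(F4)** (Ivrii [12, §4.4]; see also [9, 1]). For a ground state $\Psi$, the difference $\sigma=\rho_\Psi-\rho^{\rm TF}$ satisfies $\iint\sigma(x)\sigma(y)|x-y|^{-1}=o(Z^{5/3})$.

**(F5)** (Fefferman–Seco [8]). The function $s^2\Phi(s)$ has a single critical point $s_*$, where it attains its maximum $\lambda_*^2$. The action $S(\lambda)=\int(\Phi-\lambda^2/s^2)_+^{1/2}ds$ satisfies $S''<0$ on $(0,\lambda_*)$.

We write $\varepsilon=|h|$ and $\Pi_E=1(\varepsilon\le E)$.

## 2. Expansion around the Hartree–Fock state

Fix a nonzero radial $f\in C_c^\infty(B(0,1))$ with $f\ge0$. For $\alpha=(z,R)\in\mathbb R^3\times(0,\infty)$ put
$$f_\alpha(x)=f((x-z)/R),\qquad O_\alpha=B(z,R),\qquad d\alpha=R^{-5}dR\,dz.$$
By scaling, as in [7], we can normalize $f$ so that
$$|x-y|^{-1}=\int f_\alpha(x)f_\alpha(y)\,d\alpha. \tag{2.1}$$
We often omit the index $\alpha$.

Let $\Psi$ be a normalized $Z$-electron state of finite energy, with density matrix $\gamma$ and expectation $\langle\cdot\rangle$. Set
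$$\delta=\gamma-P,\qquad A_\alpha=d\Gamma(f_\alpha)-\operatorname{tr}f_\alpha P,\qquad\beta_\alpha=Qf_\alpha P,$$
$$H_0=d\Gamma(h)-\operatorname{tr}hP,\qquad K=\langle H_0\rangle=\operatorname{tr}\varepsilon\big(Q\gamma Q+P(1-\gamma)P\big).$$
Linearizing the Hartree–Fock functional at $P$ gives the exact identity
$$\langle H\rangle-E_{\rm HF}=K+\tfrac12\int I_\alpha\,d\alpha, \tag{2.2}$$
where
$$\begin{aligned}I_\alpha&=\Big\langle\sum_{i\ne j}f(x_i)f(x_j)\Big\rangle-2\operatorname{tr}fP\,\operatorname{tr}f\gamma+(\operatorname{tr}fP)^2+2\operatorname{tr}fPf\gamma-\operatorname{tr}fPfP\\&=\|A_\alpha\Psi\|^2-\|\beta_\alpha\|_{\rm HS}^2-\operatorname{tr}\delta f(Q-P)f.\end{aligned} \tag{2.3}$$
The first line shows that
$$I_\alpha\ge-2\operatorname{tr}f_\alpha P\,\operatorname{tr}f_\alpha\gamma. \tag{2.4}$$
Since $\gamma^2\le\gamma$, we also have
$$\|\delta(1-\Pi_E)\|_{\rm HS}^2\le\operatorname{tr}(1-\Pi_E)\big(Q\gamma Q+P(1-\gamma)P\big)\le K/E. \tag{2.5}$$

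## 3. One-body estimates

Let $r(x)$ be $|x|$ truncated to $[1/Z,r_0]$, where $r_0\le1$ is a small constant chosen below. Put
$$k(r)=\min\big((Z/r)^{1/2},r^{-2}\big),\qquad k(x)=k(r(x)).$$
Then $kr\ge1$, $kr^2\le1$ and $k^2r\le Z$, and $1/k(x)$ is 2-Lipschitz. In this section $r=r(x)$ and $k=k(x)$.

We shall use that the density at $x$ of a projection is at most $2\sup|u(x)|^2$, the supremum being over unit vectors in its range.

**Lemma 1.**

(a) *We have $\rho(x)\lesssim k^3$, $\int|X(x,y)|^2dy\lesssim k^5$, $\|X\|\lesssim Z$ and $|\mu|\lesssim1$.*

(b) *For $1/Z\le|x|\le Z^{-1/10}$,*
$$\varphi+\mu\asymp k^2,\qquad|\nabla\varphi|\lesssim k^2/r,\qquad\|1_{B(x,3r/4)}X\|\lesssim k/r,\qquad\int_{|y|>r}\rho\lesssim r^{-3}.$$

(c) *For $|x|\le2\ell$, $\ 2(\varphi+\mu)+x\cdot\nabla\varphi\ge Z/|x|-CZ^{4/3}$.*

*Proof.* By (F1)–(F3), $|\varphi|\lesssim k^2$ for $|x|\ge1/(2Z)$, uniformly in $r_0$. Cauchy–Schwarz gives $|Xu(x)|^2\le\rho(x)\int|u(y)|^2|x-y|^{-2}dy$. With Hardy's inequality this yields $\|(\varphi+X)u\|\lesssim Z\|\nabla u\|$. Hence
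$$\|1_VX\|^2\le\sup_y\int_V\frac{\rho(x)\,dx}{|x-y|^2},\qquad\|\Delta u\|\lesssim\|Fu\|+Z^2\|u\|. \tag{3.1}$$

Let $u\in\operatorname{Ran}P$ be normalized. On $\operatorname{Ran}P$ we have $-Z^2/4\le F\le0$. The inequality $\|u\|_\infty^2\lesssim\|u\|^{1/2}\|\Delta u\|^{3/2}$ therefore gives $\rho\lesssim Z^3$.

For $|x|\ge1/Z$ take $V=B(x,1/(4k))$. For $t\le0$, the function $u_t=e^{-tF}u$ has norm at most 1 and solves $(\partial_t-\Delta)u_t=(\varphi+X)u_t$. Cut it off to $(-k^{-2},0]\times V$ and apply Duhamel's formula. The heat kernel has $L^2$ norm $C|t|^{-3/4}$, so
$$|u(x)|\lesssim k^{3/2}+k^{-1/2}\|1_VX\|.$$
By (3.1), $\rho(x)\lesssim k^3+k^{-2}\sup_V\rho$. Thus the finite number $m=\sup\rho/k^3$ satisfies $m\le C+Cr_0^4m$. For small $r_0$ this proves $\rho\lesssim k^3$.

The bound on $\int|X(x,y)|^2dy$ follows by splitting at $|x-y|=1/(4k)$. We also obtain
$$\int\rho(y)|x-y|^{-2}dy\lesssim Z^{3/2}\max(|x|,1/Z)^{-1/2}+Z.$$
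This gives $\|X\|\lesssim Z$, and it gives (c) once $\mu$ is bounded.

Let $\chi$ be a cutoff to an annulus of small fixed radius $r_1$. By (F3),
$$4\pi\int\chi^2(\rho-\rho^{\rm TF})=\int\Delta(\chi^2)(\varphi-\varphi^{\rm TF})=O(r_1^{-3+\epsilon_0}),$$
so $\int\chi^2\rho\ge1$. On the other hand,
$$\mu\int\chi^2\rho\ge\operatorname{tr}\chi^2FP\ge-\int(|\nabla\chi|^2+\chi^2|\varphi|)\rho-\|\chi X\|_{\rm HS}\|\chi P\|_{\rm HS}\ge-C.$$

In (b), the lower bound on $\varphi+\mu$ follows from (F1) for $|x|\le c\ell$ and from (F3) elsewhere. The gradient bound is the interior estimate for $\Delta\varphi=4\pi\rho$. The third bound follows from (3.1), and the last from Gauss's law and neutrality. ∎

**Lemma 2.** *For $|x|\lesssim Z^{-1/9}$:*

(a) $\Pi_E(x,x)\lesssim(k+\sqrt E)(E+k/r)$ *for all $E>0$;*

(b) $\|1_{B(x,R)}\Pi_E\|^2\lesssim(R/r)\min(1,k^2R^2)$ *if $E\lesssim k/r$;*

(c) $\Pi_E(x,x)\lesssim(k^2/r)(Er/k)^{1/6}$ *if $Z\le E\lesssim k/r$.*

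*Proof.* Let $u\in\operatorname{Ran}\Pi_E$ be normalized. Put $h_0=-\Delta-\varphi-\mu$, $k'=k+\sqrt E$ and $E'=E+k/r$.

(a) Suppose $|x|\ge10/Z$. Let $w=\chi u$, where $\chi=1$ on $B(x,r/4)$ and $\chi$ is supported in $B(x,r/2)$. Lemma 1 gives $\|h_0u\|_{L^2(B(x,3r/4))}\lesssim E'$. Caccioppoli's inequality then gives $\|\nabla u\|_{L^2(B(x,r/2))}\lesssim k'$. Hence $\|h_0w\|\lesssim E'$ and $\|\nabla w\|^2\lesssim k'^2\|w\|$.

Fix a point $y$ and let $d=|\cdot-y|$. Let $\nabla_\perp$ be the angular gradient about $y$ and $\mathcal D=\partial_d+1/d$. Then $\|\mathcal Dw\|\le\|\nabla w\|$, and integration by parts gives the Morawetz identity
$$\operatorname{Re}\langle\mathcal Dw,h_0w\rangle=2\pi|w(y)|^2+\int\frac{|\nabla_\perp w|^2}d+\frac12\int(\partial_d\varphi)|w|^2.$$
Therefore
$$|w(y)|^2+\int\frac{|\nabla_\perp w|^2}d\lesssim k'E'\|w\|^{1/2}. \tag{3.2}$$

If $|x|\le10/Z$, cut off to $B(0,20/Z)$ instead. By (3.1), we again have $|w(x)|^2\lesssim\|w\|^{1/2}\|\Delta w\|^{3/2}\lesssim k'E'\|w\|^{1/2}$. This proves (a).

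(b) The claim is trivial for $R\ge r/16$, and it follows from (a) for $R\lesssim1/k$. In the remaining case, average (3.2) over $y\in B(x,4R)$. This gives
$$\int_{B(x,2R)}\big(|\nabla u|^2+R^{-2}|u|^2\big)\lesssim Rk^2/r.$$
Now test $h_0u$ against $\chi_R^2u$, where $\chi_R$ cuts off between $B(x,R)$ and $B(x,2R)$. Since $\varphi+\mu\gtrsim k^2$, we get $k^2\int_{B(x,R)}|u|^2\lesssim Rk^2/r+k/r$, as required.

(c) We may assume $E\le k/r$, so that $s=(Z/E^2)^{1/3}\in[r,\ell]$. Let $v$ be $u$ cut off between the radii $s$ and $2s$ about the origin. Since $\|X\|\lesssim Z\le E$, the argument in (a) gives $\|h_0v\|\lesssim E$. Testing against $|x|^2v$ gives $\||x|\nabla v\|^2\lesssim Zs$. The virial identity reads
$$\int\big(2(\varphi+\mu)+x\cdot\nabla\varphi\big)|v|^2=2\operatorname{Re}\langle h_0v,(x\cdot\nabla+\tfrac12)v\rangle\lesssim Z/s.$$
By Lemma 1(c), $\int|u|^2/|x|\lesssim1/s$. Hence the function $w$ in (a) has $\|w\|^2\lesssim r/s=(Er/k)^{2/3}$. Inserting this in the bound on $|w(x)|^2$ proves (c). ∎

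**Lemma 3.** $\|\delta\|_1\lesssim Z^{2/3}+Z^{1/18}K^{1/2}$.

*Proof.* Take $E=Z^{8/9}$. Use Lemma 2(a) for $|x|\le Z^{-2/9}$ and Lemma 1(b) outside. This gives $\operatorname{tr}P\Pi_E\lesssim Z^{2/3}$. By (2.5), $\|\delta P\|_1\lesssim Z^{2/3}+(ZK/E)^{1/2}$. Since $Q\delta Q\ge0$ and $\operatorname{tr}\delta=0$, we have $\|\delta\|_1\le3\|\delta P\|_1$. ∎

## 4. Particle–hole pairs

Consider the integers $j$ with $1/Z\le r_j:=2^j\ell\le Z^{-1/9}$, and put
$$\mathcal Z_j=\{\alpha:\ R\le\ell,\ r_{j-1}<\max(|z|,R)\le r_j\}.$$
For the smallest $j$ we omit the lower restriction. The remaining $\alpha$ with $R\le\ell$ form the *far set* $\mathcal F$. For $\alpha\in\mathcal F$ we have $\rho\lesssim Z^{2/3}$ on $O_\alpha$. For fixed $J$, the *bulk* is $\bigcup_{|j|\le J}\mathcal Z_j$.

A *zone* $\mathcal A$ is either a measurable subset of one $\mathcal Z_j$, with $r=r_j$, or a measurable subset of the bulk, with $r=\ell$. In the second case constants may depend on $J$. For a zone we write
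$$k=k(r),\qquad n=kr,\qquad U=\bigcup_{\alpha\in\mathcal A}O_\alpha.$$

A *scale* is a number $R\in2^{\mathbb Z}\ell$, and $\mathcal A_R$ is the part of $\mathcal A$ with radius in $(R/2,R]$. It has measure $\lesssim r^3R^{-4}$, and $\int_{\mathcal A_R}1_{O_\alpha}d\alpha\lesssim1/R$.

The singularities at the origin in Lemmas 1(a) and 2(a) are integrable. So for $\alpha\in\mathcal A_R$ and $E\lesssim k^2$,
$$\operatorname{tr}1_{O_\alpha}P\lesssim R^3k^3,\qquad\operatorname{tr}1_{O_\alpha}\Pi_E\lesssim R^3(kE+k^2/r). \tag{4.1}$$
The same bounds hold with $U,r$ in place of $O_\alpha,R$.

Let $\mathfrak K$ be the space of Hilbert–Schmidt operators from $\operatorname{Ran}P$ to $\operatorname{Ran}Q$. The pair energy on $\mathfrak K$ is $\omega\beta=\varepsilon\beta+\beta\varepsilon$. Define $M:L^2(\mathcal A)\to\mathfrak K$ by $Mg=\int g_\alpha\beta_\alpha\,d\alpha$, and let $M_R$ be its restriction to $L^2(\mathcal A_R)$. The operator $MM^*$ is additive in $\mathcal A$.

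**Lemma 4.** *In a zone,*
$$\|1(\omega\le E)M_R\|^2\lesssim R^2\min(kE+k^2/r,\,k^3),\qquad\|1(\omega>E)M_R\|^2\lesssim\frac{k^3}E,\qquad\|M_R\|^2\lesssim k^2R.$$
*The squared Hilbert–Schmidt norms obey the same bounds multiplied by $(r/R)^3$.*

*Proof.* It suffices to consider real $g$. Then $Mg=QGP$ with $G=\int g_\alpha f_\alpha\,d\alpha$, and
$$|G|^2+R^2|\nabla G|^2\lesssim R^{-1}\int g_\alpha^2\,1_{O_\alpha}\,d\alpha. \tag{4.2}$$
We have $\|1(\omega\le E)Mg\|^2\le\operatorname{tr}G^2P\Pi_E$, so the first bound follows from (4.1).

For the second bound we use the sum rule
$$\langle Mg,\omega Mg\rangle=\int|\nabla G|^2\rho+\frac12\iint\frac{|G(x)-G(y)|^2}{|x-y|}|P(x,y)|^2.$$
Since $\int_{\mathcal A_R}|f_\alpha(x)-f_\alpha(y)|^2d\alpha\lesssim|x-y|/R^2$, both terms are
$$\lesssim R^{-3}\int g_\alpha^2\operatorname{tr}1_{O_\alpha}P\,d\alpha\lesssim k^3\|g\|^2.$$
Taking $E=k/R$ gives the third bound. For the Hilbert–Schmidt norms, apply the same estimates to $G=f_\alpha$ and integrate over $\mathcal A_R$. ∎

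For $0<a\le1$ it follows that
$$\int_{R>a\ell}\|\beta_\alpha\|_{\rm HS}^2\,d\alpha\lesssim a^{-2}Z. \tag{4.3}$$
Indeed, at a scale $R\le\ell$ the sets $\mathcal Z_j$ contribute $\lesssim R^{-2}\sum_jk(r_j)^2r_j^3\lesssim Z^{1/3}R^{-2}$. By Lemma 1(b), $\mathcal F$ contributes $\lesssim Z^{1/3}/R$. For larger scales, note that
$$\int\|\beta_\alpha\|_{\rm HS}^2\,dz\asymp R^3\iint\min(1,|x-y|^2/R^2)\,|P(x,y)|^2.$$
The last integral decreases in $R$. So a scale $R>\ell$ contributes at most $C\ell/R$ times as much as the scale $\ell$.

### The second-order energy

Given a cutoff $\kappa>0$, put
$$\Pi=\Pi_\kappa,\qquad p=P(1-\Pi),\qquad q=Q(1-\Pi),\qquad b_\alpha=d\Gamma(pf_\alpha q).$$
For any set $\mathcal A$ define
$$w(\mathcal A)=\tfrac12\int_{\mathcal A}(b_\alpha^*)^2\Omega\,d\alpha,\qquad\mathcal E(\mathcal A)=\langle w,H_0^{-1}w\rangle.$$
Since $w$ is additive in $\mathcal A$, the triangle inequality applies to $\mathcal E^{1/2}$.

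On $\mathfrak K\otimes\mathfrak K$ use the inner product $\langle W,W'\rangle_*=\frac12\langle W,(\omega_1+\omega_2)^{-1}W'\rangle$. Let $W=\int_{\mathcal A}qf_\alpha p\otimes qf_\alpha p\,d\alpha$, and let $\mathsf s$ exchange the two hole variables. The anticommutation relations give
$$\mathcal E=\langle W,(1-\mathsf s)W\rangle_*\le2\|W\|_*^2\lesssim\kappa^{-1}\|M\|^2\|M\|_{\rm HS}^2. \tag{4.4}$$

In a zone, write $W_R=W(\mathcal A_R)$. Let $W_R^{\rm low}$ be its part with $\omega_1+\omega_2\le k/r$. For $E=2^mk/r$ with $m\ge1$, let $W_R^E$ be its part with $\omega_1+\omega_2\in(E/2,E]$.

**Lemma 5.** *With $E_R=k\min(k,1/R)$,*
$$\|W_R^E\|_*^2\lesssim n^3\min(1,kR)\min(E/E_R,E_R/E),\qquad\|W_R^{\rm low}\|_*^2\lesssim k^4rR/\kappa. \tag{4.5}$$
*If a zone meets at most $m$ scales $R\ge1/k$, then $\mathcal E\lesssim(1+m)n^3+k^4r^2/\kappa$.*

*Proof.* In $W_R^E$ both pair energies are at most $E$, and one exceeds $E/4$. Hence
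$$\|W_R^E\|_*^2\lesssim E^{-1}\|1(E/4<\omega\le E)M_R\|^2\,\|1(\omega\le E)M_R\|_{\rm HS}^2.$$
If $R\ge1/k$ and $E\ge E_R$, use the second and third bounds of Lemma 4. In the other cases use the first bound twice. The same argument handles $W_R^{\rm low}$, whose energy denominator is at least $\kappa$.

For the last claim, different values of $E$ are orthogonal. Sum the scales $R\ge1/k$ by Young's convolution inequality. Sum the smaller scales and the low parts by the triangle inequality. ∎

## 5. The lower bound in a zone

**Proposition 6.** *Let $Z^{-1/100}\le\theta\le1$, and let $\mathcal A$ be a zone on which $krR\le\theta^3$. Take $\kappa=\theta k/r$ and $\mathcal A'=\{\alpha\in\mathcal A:R>1/(\theta\kappa)\}$. Then*
$$\tfrac12\int_{\mathcal A}I_\alpha\ge\tfrac12\int_{\mathcal A'}\langle A_\alpha\rangle^2-2\sqrt{K\mathcal E(\mathcal A')}-C\Big(\theta K+\theta^{-4}n^3+\frac Lr\operatorname{tr}1_U\Pi\Big).$$

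*Proof.* Note that $k\ge Z^{2/9}$ and $k/r\ge Z^{1/3}$. By (2.5) and (4.1), $\operatorname{tr}1_U\gamma\lesssim n^3+K/\kappa$. So by (2.4), the set $\mathcal A\setminus\mathcal A'$ costs at most
$$Ck^3(\theta\kappa)^{-2}(n^3+K/\kappa)\lesssim\theta^{-4}n^3+\theta K.$$
From now on all integrals, and $M$, refer to $\mathcal A'$. By its definition and Lemma 4,
$$\sup_x\int f_\alpha(x)^2d\alpha\lesssim\theta\kappa,\qquad\|M\|^2\lesssim\theta^2\kappa. \tag{5.1}$$

**Step 1: completing a square.** Put $b'=d\Gamma(\Pi fq+pf\Pi)$, $B=b+b'$ and $A_0=A-B-B^*$. Then
$$A^2=|A_0+2B|^2+B^2+B^{*2}-2B^*B+[B,B^*]+[A_0,B^*]+[B,A_0].$$
Let $G_+=fQ\Pi f$, $G_-=fP\Pi f$ and $G=G_++G_-$. Multiplying the $3\times3$ block matrices for $1=p+\Pi+q$ shows that the three commutators sum to
$$d\Gamma\big(fqf-qfqfq-fpf+pfpfp+(1-q)G(1-q)-(1-p)G(1-p)\big).$$
Inserting this in (2.3) gives
$$\begin{aligned}I_\alpha={}&\|(A_0+2B)\Psi\|^2+2\operatorname{Re}\langle B^2\rangle-2\|B\Psi\|^2\\&-\operatorname{tr}\gamma\,qfqfq-\operatorname{tr}(1-\gamma)pfpfp-\operatorname{tr}P\Pi G_++\operatorname{tr}\delta G',\end{aligned} \tag{5.2}$$
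where $G'=(1-q)G(1-q)-(1-p)G(1-p)-G_++G_-$.

The first term is at least $(\operatorname{Re}\langle A_0+2B\rangle)^2=\langle A\rangle^2$. By (5.1) and (2.5), the first two traces integrate to $O(\theta K)$.

For the last two traces, let $\mathbf G_\pm=\int G_\pm\,d\alpha$. Then $\mathbf G_\pm=1_U\mathbf G_\pm1_U$, and Lemma 2(b) gives
$$0\le\mathbf G_\pm\le\int\|1_{O_\alpha}\Pi\|^2f_\alpha^2\,d\alpha\lesssim r^{-1}\ln(2n).$$
Each block of $\int G'd\alpha$ is a bounded linear combination of the corresponding blocks of $\mathbf G_\pm$. Estimate the $\Pi\Pi$ block in trace norm and the $qq$ block by (2.5). Every other block has $p$ or $q$ on one side and $p$ or $\Pi$ on the other, so (2.5), (4.1) and Cauchy–Schwarz apply. The last two traces therefore cost at most
$$\frac{C\ln(2n)}r\Big(\operatorname{tr}1_U\Pi+\frac K\kappa+\sqrt{\frac{n^3K}\kappa}\Big)\lesssim\frac Lr\operatorname{tr}1_U\Pi+\theta K+\theta^{-2}n^3.$$

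**Step 2: pair annihilation.** We claim that
$$\int_{\mathcal A_R'}\big(\|b\Psi\|^2+\|b'\Psi\|^2\big)d\alpha\lesssim\theta^{-2}kr^2(R/r)^{3/2}K. \tag{5.3}$$
Expand $d\Gamma(S^*T)=\sum_ma^*(S^*e_m)a(T^*e_m)$ in an orthonormal basis. This gives
$$\|d\Gamma(S^*T)\Psi\|^2\le\|S\|_{\rm HS}^2\operatorname{tr}\gamma T^*T,\qquad\|d\Gamma(T^*S)\Psi\|^2\le\|S\|_{\rm HS}^2\operatorname{tr}(1-\gamma)T^*T, \tag{5.4}$$
the second inequality provided $TS^*=0$.

Let $E_m=2^m\kappa$, and let $m_*$ be the least $m\ge0$ with $E_m\ge k^2$. For $m<m_*$, let $p_m,q_m$ be the parts of $p,q$ with $\varepsilon\in(E_m,E_{m+1}]$. For $m=m_*$ use $(E_{m_*},\infty)$. Then
$$pfq=\sum_m(p_{\le m}fq_m+p_mfq_{<m}).$$
In each term, call the factor with index $m$ by the name $c$ and the other factor $a$. By (4.1), $\operatorname{tr}1_{O_\alpha}a\lesssim R^3kE_m/\theta$. We apply (5.4) in two ways and integrate over $\mathcal A'_R$.

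- The choice $S=f^{1/2}a$, $T=f^{1/2}c$ gives the bound $C\theta^{-1}kr^2(R/r)^2K$.
- The choice $S=cfa$, $T=c$ gives $\|1(\omega>E_m)M_R\|_{\rm HS}^2K/E_m\lesssim\theta^{-2}kr^2(r/R)^34^{-m}K$.

Take the geometric mean with weights $9/10$ and $1/10$, and sum over $m$ by the triangle inequality. This proves (5.3) for $b$. For $b'$, use the first choice with $a=\Pi$.

Summing over scales gives $\int(\|b\Psi\|^2+\|b'\Psi\|^2)\lesssim\theta K$. For $b_t=d\Gamma(e^{-t\varepsilon}pfqe^{-t\varepsilon})$, multiply $S$ and $T$ on the right by $e^{-t\varepsilon}$. The same proof gives
$$\int\|b_t\Psi\|^2d\alpha\lesssim e^{-4t\kappa}\theta K. \tag{5.5}$$

The operators $b$ and $b'$ commute, so $B^2-b^2=b'(2b+b')$. Also
$$\|b'^*\Psi\|^2\le\|b'\Psi\|^2+\operatorname{tr}f^2\Pi,\qquad\int_{\mathcal A_R'}\operatorname{tr}f^2\Pi\,d\alpha\lesssim n^2/R.$$
Applying Cauchy–Schwarz and (5.3) at each scale, we find
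$$\int|\langle B^2-b^2\rangle|\,d\alpha\lesssim\theta K+\theta^{-1}\sqrt{n^3K}\sum_R(R/r)^{1/4}\lesssim\theta K+\theta^{-3}n^3.$$

**Step 3: the main term.** With $\mathcal W=\frac12\int b^2d\alpha$, it remains to prove
$$|\langle\mathcal W\rangle|^2\le K(\mathcal E+C\theta^3K). \tag{5.6}$$
Approximating $\varepsilon$ from below by step functions of itself, we may assume that $\operatorname{Ran}p$ and $\operatorname{Ran}q$ have bases of eigenvectors $u_i$ with eigenvalues $e_i\ge\kappa$. Put $c_i=a(u_i)$ for $u_i\in\operatorname{Ran}q$, and $c_i=a^*(u_i)$ for $u_i\in\operatorname{Ran}p$. Then $c_i\Omega=0$ and $\sum e_i\|c_i\Psi\|^2\le K$.

Define
$$\mathsf S=\tfrac12\int_0^\infty dt\int b_t^2\,d\alpha,\qquad T_i=[\mathsf S,c_i^*],\qquad U_{ij}=\{T_i,c_j^*\}.$$
Since $\partial_tb_t=-[b_t,H_0]$, we have $\mathcal W=[\mathsf S,H_0]=\sum e_iT_ic_i$. Hence $|\langle\mathcal W\rangle|^2\le K\sum e_i\|T_i^*\Psi\|^2$.

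Each $T_i$ is cubic in the $c_j$. Normal ordering gives
$$T_iT_i^*+T_i^*T_i=\|T_i^*\Omega\|^2+\sum_j|U_{ij}|^2-\tfrac12\sum_{j,l}\big|[U_{ij},c_l^*]\big|^2.$$
Since $\mathsf S^*\Omega=H_0^{-1}w$, we have $\sum e_i\|T_i^*\Omega\|^2=\mathcal E$. So it suffices to show that $\sum_{i,j}e_i\|U_{ij}\Psi\|^2\lesssim\theta^3K$.

With $d_i=[b_t,c_i^*]$ we have
$$U_{ij}=\int_0^\infty dt\int\big(\{d_i,c_j^*\}\,b_t+d_id_j\big)\,d\alpha.$$
Both terms contain a factor $e^{-te_i}$. We remove it by the inequality
$$e_i\Big\|\int_0^\infty e^{-te_i}v(t)\,dt\Big\|^2\le\tfrac12\int_0^\infty\|v(t)\|^2dt.$$

Up to sign, $\{d_i,c_j^*\}$ is $e^{-t(e_i+e_j)}$ times a matrix element of $pf_\alpha q$. At fixed $t$, the first term therefore contributes at most $2\|M\|^2\int\|b_t\Psi\|^2d\alpha$ to the sum over $i,j$.

For the second term, note that $d_i=d_i[f]$ is linear in $f$. Explicitly,
$$d_j=\pm e^{-te_j}\int f(y)u_j^\sharp(y)\psi(y)\,dy,$$
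where $y$ includes the spin variable and

- $u_j^\sharp=\bar u_j$ and $\psi(y)=a(e^{-t\varepsilon}q\delta_y)$ if $u_j\in\operatorname{Ran}p$;
- $u_j^\sharp=u_j$ and $\psi(y)=a^*(e^{-t\varepsilon}p\delta_y)$ if $u_j\in\operatorname{Ran}q$.

Here $\delta_y$ is the point mass at $y$. In both cases $\int\|\psi(y)\Psi\|^2dy\le e^{-2t\kappa}K/\kappa$.

Let $v_y=\int f_\alpha(y)f_\alpha\,d\alpha$. Then
$$\int d_id_j\Psi\,d\alpha=\pm e^{-te_j}\int u_j^\sharp(y)\,d_i[v_y]\,\psi(y)\Psi\,dy,$$
and
$$\sum_ie^{2te_i}\|d_i[v_y]\|^2\le2\|Qv_yP\|_{\rm HS}^2\le2\|M\|^2\int f_\alpha(y)^2d\alpha\lesssim\theta\kappa\|M\|^2.$$
By Bessel's inequality in $j$, the second term contributes at most $C\|M\|^2e^{-2t\kappa}\theta K$.

Now integrate in $t$ and use (5.5) and (5.1). We obtain
$$\sum_{i,j}e_i\|U_{ij}\Psi\|^2\lesssim\theta K\|M\|^2/\kappa\lesssim\theta^3K.$$
This proves (5.6), and with it the proposition. ∎

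## 6. The global bound and the levels near the Fermi energy

Fix $J$ and then a small $\theta$. We divide the integral in (2.2) into four parts.

1. **The sets $\mathcal Z_j$ with $|j|>J$.** Apply Proposition 6 with $\theta_j=2^{-|j|/100}$. This is allowed because $krR\le2^{-|j|}$. Here $n^3\le2^{-3|j|/2}Z$, and Lemma 5 gives
$$2\sqrt{K\mathcal E}\le\theta_jK+C\theta_j^{-2}n^3L.$$
For $j>0$, (4.1) gives $r^{-1}\operatorname{tr}1_U\Pi\lesssim2^{-3j}Z$. For $j<0$, Lemma 2(c) gives $r^{-1}\operatorname{tr}1_U\Pi\lesssim\theta_j^{1/6}Z$. The total cost is at most $\eta_J(K+ZL)$, where $\eta_J\to0$ as $J\to\infty$.

2. **The part of the bulk with $R\le\theta^3\ell$.** Apply Proposition 6, which here has $\kappa=\theta Z$. Denote the resulting set $\mathcal A'$ by $\mathcal B$.

3. **The rest of the bulk, and all $R>\ell$.** Use the second line of (2.3). By (4.3) and Lemma 3, the cost is at most $C\theta^{-6}Z+C(\theta^3\ell)^{-1}\|\delta\|_1\le\theta K+C_\theta Z$.

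4. **The far set.** By (2.4), the cost is at most $CZ^{2/3}\ell^2Z=CZ$.

Let $\mathcal G$ be the union of all the sets $\mathcal A'$ and the set in item 3. Let $U_J=\{2^{-J-2}\ell\le|x|\le2^{J+1}\ell\}$. We have shown that
$$\begin{aligned}\langle H\rangle-E_{\rm HF}\ge{}&(1-\eta_J-C_J\theta)K-2\sqrt{K\mathcal E(\mathcal B)}+\tfrac12\int_{\mathcal G}\langle A_\alpha\rangle^2d\alpha\\&-\big(\eta_J+C_JZ^{-2/3}\operatorname{tr}1_{U_J}\Pi_{\theta Z}\big)ZL-C_{J,\theta}Z.\end{aligned} \tag{6.1}$$

Now let $\Psi$ be a ground state, so that the left side is nonpositive. Choose $J$ and $\theta$ with $\eta_J+C_J\theta\le1/2$. Lemma 5 and (4.1) then give
$$K+\int_{\mathcal G}\langle A_\alpha\rangle^2d\alpha\lesssim ZL. \tag{6.2}$$
By Lemma 3, this proves $\|\gamma-P\|_1\lesssim Z^{2/3}$. It also transfers Ivrii's estimate (F4) to the Hartree–Fock potential.

Below, an *annulus* is a set $\{\ell/\Lambda\le|x|\le\Lambda\ell\}$ with $\Lambda$ fixed.

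**Lemma 7.** *On every annulus $V$, $\ \int_V|\varphi-\varphi^{\rm TF}|^2=o(Z)$.*

*Proof.* By (2.1), $\varphi^{\rm TF}-\varphi=\int g_\alpha f_\alpha\,d\alpha$, where
$$g_\alpha=\int f_\alpha(\rho-\rho^{\rm TF})=\int f_\alpha(\rho_\Psi-\rho^{\rm TF})-\langle A_\alpha\rangle.$$
By (F4) and (6.2), $\int_{\mathcal G}g_\alpha^2=o(Z^{5/3})$. Put $G=\int_{\mathcal G}g_\alpha f_\alpha\,d\alpha$. Duality in (2.1) gives $\|\nabla G\|^2\le4\pi\int_{\mathcal G}g_\alpha^2$. Hardy's inequality then gives $\int_VG^2=o(Z)$.

Any $\alpha\notin\mathcal G$ whose ball meets $V$ has $R\lesssim1/Z$. Near $V$ both densities are $O(Z^2)$, so these $\alpha$ contribute $O(1)$ pointwise. ∎

**Lemma 8.** *On every annulus $V$,*
$$\lim_{\theta\to0}\limsup_{Z\to\infty}Z^{-2/3}\operatorname{tr}1_V\Pi_{\theta Z}=0.$$

*Proof.* Let $\Pi=\Pi_{\theta Z}$. On any annulus $V'$, Lemma 2(a) gives $\Pi(x,x)\lesssim Z^{5/3}$. Write $-\Delta-\varphi^{\rm TF}=h+\mu+X+(\varphi-\varphi^{\rm TF})$. Lemmas 1(a) and 7 give
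$$\|1_{V'}(-\Delta-\varphi^{\rm TF})\Pi\|_{\rm HS}\le(C_{V'}\theta+o(1))Z^{4/3}.$$

Rescale lengths by $\ell$ and put $\hbar=Z^{-1/3}$. Then $V,V'$ correspond to fixed radial intervals $I,I'$. Decompose into channels $\nu=(l,m,\text{spin})$, and set
$$\lambda=\hbar(l+\tfrac12),\qquad H_\lambda=-\hbar^2\partial_s^2+\lambda^2/s^2-\Phi.$$
Let $T_\nu$ be $\Pi$ followed by the map to the radial function in channel $\nu$. It is a contraction into $L^2(0,\infty)$, and
$$\sum_\nu\|1_{I'}H_\lambda T_\nu\|_{\rm HS}^2\le C_{I'}\theta^2+o(1),\qquad\sum_\nu\|1_{I'}T_\nu\|_{\rm HS}^2\le C_{I'}\hbar^{-2}. \tag{6.3}$$

Fix a small $c>0$ and let $I_c=I\setminus(s_*-c,s_*+c)$. We construct an interval $I'\supset I$ and subspaces $N_l\subset L^2(I_c)$ with two properties. First,
$$\sum_l(2l+1)\dim N_l\le(Cc+o(1))\hbar^{-2}.$$
Second, for all $v\in H^2(I')$,
$$\operatorname{dist}_{L^2(I_c)}(v,N_l)\le C_c\big(\hbar^{-1}\|H_\lambda v\|_{L^2(I')}+\hbar\|v\|_{L^2(I')}\big). \tag{6.4}$$

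*Case $\lambda\le c$.* The interval $I$ is classically allowed, uniformly in $\lambda$. Take for $N_l$ the two-dimensional solution space of $H_\lambda v=0$. Then (6.4) follows from Gronwall's inequality for $\hbar^2|v'|^2+(\Phi-\lambda^2/s^2)|v|^2$.

*Case $\lambda\ge\lambda_*-c'$.* Choose $c'>0$ so small that a neighbourhood of $I_c$ is uniformly forbidden. Take $N_l=0$. Testing $H_\lambda v$ against $\chi^2v$ gives the elliptic estimate
$$\|\chi v\|+\|\hbar(\chi v)'\|\lesssim\|H_\lambda v\|+\hbar\|v\|$$
for cutoffs $\chi$ supported in a forbidden region. This implies (6.4).

*Case $c<\lambda<\lambda_*-c'$.* By (F5) there is a single well with simple turning points. Choose $I'$ to contain $I$ and all these wells in its interior. By the one-dimensional Bohr–Sommerfeld rule, there is $c_1>0$ such that the Dirichlet realization of $H_\lambda$ on $I'$ has at most one eigenvalue in $[-c_1\hbar,c_1\hbar]$, and none unless
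$$\operatorname{dist}\big(S(\lambda)/(\pi\hbar)-\tfrac12,\ \mathbb Z\big)\le c. \tag{6.5}$$
Let $N_l$ be the corresponding eigenspace. Cutting $v$ off near the ends of $I'$ changes $H_\lambda v$ by $O(\|H_\lambda v\|+\hbar^2\|v\|)$, by the elliptic estimate. The spectral theorem then gives (6.4).

Since $S''<0$, van der Corput's second derivative test gives $\sum_le^{2ijS(\lambda)/\hbar}=O_j(\hbar^{-1/2})$ over this range, for each integer $j\neq0$. By Weyl's criterion, only a fraction $2c+o(1)$ of these $l$ satisfy (6.5). This gives the dimension count.

By the pointwise bound on $\Pi$, the set $I\setminus I_c$ contributes at most $C_Vc\hbar^{-2}$ to the trace. Combining this with (6.3) and (6.4), we find
$$\hbar^2\operatorname{tr}1_V\Pi\le C_Vc+C_c\theta^2+o(1).$$
Let $\hbar\to0$, then $\theta\to0$, then $c\to0$. ∎

## 7. The constant

Let $V_J=\{2^{-J-1}\ell<|x|\le2^J\ell\}$.

**Proposition 9.** *Fix $J$ and $c_0>0$, and let $c_0Z\le\kappa\le ZL^4$. Choose scales $R_0\asymp Z^{-2/3}L^5$ and $R_1\asymp\ell L^{-5}$. If a subset $\mathcal B$ of the bulk contains $\mathcal M=\{z\in V_J,\ R_0<R\le R_1\}$, then*
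$$\mathcal E(\mathcal B)=c_*L\int_{V_J}\rho^{\rm TF}+o(ZL).$$

*Proof.* Here $r=\ell$, $k=Z^{2/3}$ and $n^3=Z$.

**Step 1: reductions.** By Lemma 5, $\mathcal E(\mathcal B\setminus\mathcal M)\lesssim Z\ln L$. So we may take $\mathcal B=\mathcal M$.

Next we discard the exchange term in (4.4). With $\beta=e^{-t\omega/2}(qf_\alpha p)$, and $\beta'$ defined likewise for $\alpha'$, it equals
$$\langle W,\mathsf sW\rangle_*=\tfrac12\int_0^\infty dt\iint\operatorname{tr}(\beta^*\beta')^2\,d\alpha\,d\alpha'.$$
We have $|\operatorname{tr}(\beta^*\beta')^2|\le\operatorname{tr}\beta\beta^*\beta'\beta'^*$ and $\int\beta\beta^*d\alpha\lesssim1/R_0$. Lemma 4, summed over dyadic energies, gives $\int dt\int\|\beta'\|_{\rm HS}^2d\alpha'\lesssim Lk\ell^3/R_0$. So the exchange term is $O(ZL/(kR_0)^2)=o(Z)$.

The part of (2.1) at scale $R$ has Fourier transform $4\pi|\xi|^{-2}m(R|\xi|)$, where
$$m\ge0,\qquad\sum_Rm(R\xi)=1,\qquad\int_0^\infty m(\xi)\frac{d\xi}\xi=\ln2.$$
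We shall show that, for a fixed ratio $R'/R$ and uniformly in the scales of $\mathcal M$,
$$\langle W_R,W_{R'}\rangle_*=\frac{1-\ln2}{\pi^2}\int_{V_J}\rho^{\rm TF}\int_0^\infty m(R\xi)m(R'\xi)\frac{d\xi}\xi+o(Z). \tag{7.1}$$
This suffices. Indeed, (4.5) gives $|\langle W_R,W_{R'}\rangle_*|\lesssim Z(R'/R)^{1/3}$ for $R'\le R$, so we may sum over ratios by dominated convergence. The number of scales is $(1+o(1))L/(3\ln2)$.

To prove (7.1), write
$$\langle W_R,W_{R'}\rangle_*=\tfrac12\int_0^\infty dt\iint C_t(\alpha,\alpha')^2\,d\alpha\,d\alpha',\qquad C_t=\iint f_\alpha(x)Y_t(x,y)f_{\alpha'}(y)\,dx\,dy,$$
where
$$Y_t(x,y)=\operatorname{tr}_{\mathbb C^2}\big[(qe^{-t\varepsilon})(x,y)\,(pe^{-t\varepsilon})(y,x)\big].$$
By (4.5), the times with $tk/R\notin[1/N,N]$ contribute at most $(\eta_N+o(1))Z$, where $\eta_N\to0$ as $N\to\infty$. So we may assume $t\asymp R/k$.

**Step 2: the Green function.** Fix a small $c>0$. Call $y\in U_J$ *good* if
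$$\int_{B(y,d)}|\varphi-\varphi^{\rm TF}|^2\le Z^2d^3\qquad\text{for all }d\le c\ell.$$
By Lemma 7 and the Hardy–Littlewood maximal inequality, the other points have measure $o(\ell^3)$.

For a good $y$, put
$$k_y=\varphi^{\rm TF}(y)^{1/2},\qquad E=2k_y/R,\qquad d=|x-y|,\qquad\tau=d/R.$$
Note that $Z$, $\kappa$ and $R^{-2}$ are all $o(E)$.

For $d\le c\ell$, let $\vartheta(x)$ be the distance from $y$ in the smooth metric $\varphi^{\rm TF}dx^2$. For larger $d$, set $\vartheta=k_yd$. In the first region $|\nabla\vartheta|^2=\varphi^{\rm TF}$, and
$$\partial_d\vartheta=k_y+O(kd/\ell),\qquad\partial_d^2\vartheta=O(k/\ell),\qquad\Delta\vartheta=2k_y/d+O(k/\ell).$$
Fix $\zeta$ with $\operatorname{Im}\zeta>0$, and let $u=e^{i\vartheta+i\zeta\tau}/(4\pi d)$. Direct differentiation gives, for $d\le c\ell$,
$$(-\Delta-\varphi^{\rm TF}-E\zeta)u=\delta_y+O\big(R^{-2}+(1+\tau)k/\ell\big)|u|.$$
We have $\|u\|^2=R/(8\pi\operatorname{Im}\zeta)$. The terms $\mu$, $X$ and $\varphi-\varphi^{\rm TF}$, and a cutoff at $d\asymp c\ell$, each add $O(Z\|u\|)$ in $L^2$. For $\varphi-\varphi^{\rm TF}$ this holds because $y$ is good and $|u|$ is radially decreasing. Hence, for either spin direction,
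$$(h/E-\zeta)^{-1}\delta_y=Eu+o(E\sqrt R)\quad\text{in }L^2. \tag{7.2}$$
The same holds with $\bar\zeta,\bar u$ in place of $\zeta,u$.

For $a\in L^2(\mathbb R)$ define
$$\mathcal Ua(x)=\frac E{4\pi^2d}\int a(s)\sin(\vartheta+s\tau)\,ds.$$
By Plancherel's theorem, $\|\mathcal Ua\|\lesssim E\sqrt R\,\|a\|_2$. Formula (7.2) says that
$$a(h/E)\delta_y=\mathcal Ua+o(E\sqrt R) \tag{7.3}$$
for the functions $a(s)=(s-\zeta)^{-1}$ with $\zeta\notin\mathbb R$. These span a dense subspace of $L^2(\mathbb R)$.

Let $\nu$ be the spectral measure of $h/E$ for $\delta_y$, divided by $E^2R$. Taking norms in (7.2) gives $\int|s-\zeta|^{-2}d\nu\to1/(8\pi\operatorname{Im}\zeta)$. By uniqueness of the Herglotz representation, $d\nu/(1+s^2)$ converges weakly to $ds/(8\pi^2(1+s^2))$, with no loss of mass. By approximation, (7.3) therefore extends to
$$a_\pm(s)=1(\pm s>\kappa/E)\,e^{-T|s|},\qquad T=tE\asymp1.$$
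That is,
$$a_\pm(h/E)\delta_y=\frac E{4\pi^2d}\operatorname{Im}\frac{e^{i\vartheta}}{T\mp i\tau}+o(E\sqrt R).$$
Multiply these two formulas and sum over spin. Up to $o(k^2/R)$ in $L^1(dx)$,
$$Y_t(x,y)=\frac{E^2}{16\pi^4d^2}\Big[\frac{T^2-\tau^2}{(T^2+\tau^2)^2}-\frac{\cos2\vartheta}{T^2+\tau^2}\Big]. \tag{7.4}$$
The argument applies along any sequence of admissible $(Z,R,t,y)$, so the error is uniform.

**Step 3: integration.** Let $Y_t^0$ be the first term of (7.4), and put
$$\eta(y)=\sup\Big\{\Big|\int G(x)(Y_t-Y_t^0)(x,y)\,dx\Big|:\ |G|+R|\nabla G|\le1\Big\}.$$
By Lemma 2(a), $\eta(y)\lesssim k^2/R$ for all $y\in U_J$.

For good $y$ we have $\eta(y)=o(k^2/R)$. To see this, integrate the oscillating term by parts along rays on $\tau\le N$, which gains a factor $O_N(1/(kR))$. Its tail $\tau>N$ has relative size $O(1/N)$.

By duality in $L^2(d\alpha)$ and (4.2), replacing $Y_t$ by $Y_t^0$ changes $C_t$ by a function whose squared $L^2(d\alpha\,d\alpha')$ norm is
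$$\lesssim R\int_{U_J}\eta^2=o(k^4\ell^3/R).$$
The same argument bounds $\iint|C_t|^2$ by $Ck^4\ell^3/R$. After integration over $t\asymp R/k$, the error is $o(Z)$.

Write $\alpha'=(z',\cdot)$. The kernel $Y^0_t$ is integrable on the scale $R\ll\ell$ and depends continuously on $k_y$ in $L^1$. So, with the same error, we may replace $k_y$ by $k_{z'}$ and let $z$ range over $\mathbb R^3$.

The identity $\int_0^\infty\frac{a^2-d^2}{(a^2+d^2)^2}\cos(bd)\,\mathrm dd=\frac\pi2be^{-ab}$ gives
$$\widehat{Y_t^0}(\xi)=\frac{k_{z'}^2|\xi|}{2\pi^2}\int_0^1s\,e^{-2tk_{z'}|\xi|s}\,ds.$$
Since $\int_0^1\!\int_0^1\frac{ss'}{s+s'}\,ds\,ds'=\frac23(1-\ln2)$, we get
$$\int_0^\infty\widehat{Y_t^0}(\xi)^2\,dt=\frac{(1-\ln2)\,k_{z'}^3|\xi|}{12\pi^4}.$$
By Plancherel's theorem, the main term of $\langle W_R,W_{R'}\rangle_*$ is therefore
$$\frac12\int_{V_J}dz'\int\frac{d^3\xi}{(2\pi)^3}\,\frac{16\pi^2m(R|\xi|)m(R'|\xi|)}{|\xi|^4}\cdot\frac{(1-\ln2)\,k_{z'}^3|\xi|}{12\pi^4}.$$
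As $k_{z'}^3=3\pi^2\rho^{\rm TF}(z')$, this is (7.1). ∎

## 8. Proof of the theorem

The trace norm bound was proved after (6.2).

**Lower bound.** Minimize the right side of (6.1) over $K\ge0$ and use Proposition 9. This gives
$$\liminf_{Z\to\infty}\frac{E-E_{\rm HF}}{ZL}\ge-\frac{c_*}{1-\eta_J-C_J\theta}-\eta_J-C_J\limsup_{Z\to\infty}Z^{-2/3}\operatorname{tr}1_{U_J}\Pi_{\theta Z}.$$
Let $\theta\to0$, using Lemma 8, and then let $J\to\infty$. The right side tends to $-c_*$.

**Upper bound.** Take $\kappa=ZL^4$, and let $w$, $\mathcal E$ and $M$ refer to the set of all $\alpha$. The parts outside the bulk are estimated as follows.

- By Lemma 5, $\sum_{|j|>J}\mathcal E(\mathcal Z_j)^{1/2}\lesssim2^{-3J/4}(ZL)^{1/2}+L(Z^2/\kappa)^{1/2}$.
- By (4.3) and (4.4), $\mathcal E(\{R>\ell\})\lesssim Z^2/\kappa$.
- On $\mathcal F$, (4.2) gives $\|M_R\|^2\lesssim Z^{2/3}R^2$, and $\|M_R\|_{\rm HS}^2\lesssim Z/R$. Hence $\mathcal E(\mathcal F)\lesssim Z^{4/3}/\kappa$.

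Combine these with Proposition 9 and let $J\to\infty$. We obtain
$$\mathcal E=(c_*+o(1))ZL.$$
The same decomposition and Lemma 4 give $\|M\|^2\lesssim ZL$.

Our trial state is $\Omega-\Xi$, where $\Xi=H_0^{-1}w$. The vector $w$ is the component of $H\Omega$ with two particles in $\operatorname{Ran}q$ and two holes in $\operatorname{Ran}p$. Hence
$$\langle\Xi,\Omega\rangle=0,\qquad\langle\Xi,H\Omega\rangle=\langle\Xi,H_0\Xi\rangle=\mathcal E,\qquad\|\Xi\|^2\le\mathcal E/\kappa=o(1).$$

On states with exactly two particles and two holes, (2.2) and (2.3) give the quadratic form identity
$$H-E_{\rm HF}=H_0+\int|d\Gamma(Pf_\alpha Q)|^2d\alpha+\sum_{1\le i<j\le4}\frac{\pm1}{|x_i-x_j|},$$
where the $x_i$ are the positions of the four excitations.

The middle term acts as $MM^*$ on each of the four particle–hole pairs, so it is at most $4\|M\|^2$. For the last term we use $h\ge-\Delta-Z/|x|$, which gives
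$$|x-y|^{-1}\le-\Delta_x/Z+Z/4\le2\varepsilon_x/Z+CZ.$$
Therefore
$$\langle\Xi,(H-E_{\rm HF})\Xi\rangle\le\mathcal E+CZL\|\Xi\|^2+C\mathcal E/Z=(1+o(1))\mathcal E.$$
By the variational principle,
$$E-E_{\rm HF}\le\frac{-2\mathcal E+(1+o(1))\mathcal E}{1+\|\Xi\|^2}=-(c_*+o(1))Z\ln Z.\qquad∎$$
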